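\documentclass[a4paper, 11pt]{article}

\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\usepackage[shortlabels]{enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand*{\prob}[1]{\mathbb P(#1)}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\be}{\bm e}
\newcommand{\tO}{\widetilde O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The law of mass action for dissipative particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider dissipative particle systems on $\Z^d$ with $d\ge3$. Particles of finitely many types perform random walks, at speeds depending on their types, and react in pairs according to arbitrary random rules that lose energy. We give a criterion, read off from Smoluchowski's rate equation, under which that equation describes the system for all time at any sufficiently small fixed initial density. The relative error tends to zero as time goes to infinity, so we obtain the exact asymptotics of the densities. Every system whose classical rate equation has a stable solution of order $1/t$ satisfies the criterion in all sufficiently high dimensions. For symmetric annihilation models it holds above the segregation dimension predicted in the physics literature. In particular, at low density, mutual annihilation of three or more types does not segregate in any dimension $d\ge3$. The proofs use neither duality nor monotonicity.
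\end{abstract}

\section{Introduction}

The classical description of chemicals that diffuse and react on contact is the law of mass action: each reaction proceeds at a rate proportional to the product of the densities of its inputs, with a constant computed by Smoluchowski \cite{Smo16} from the two-particle problem. A central question in the theory of diffusion-limited reactions is whether this law gives the correct behaviour at large times. For $d\le2$ it fails because random walk is recurrent. It can also fail for $d\ge3$, because the types may \emph{segregate} into large domains within which there is nothing to react with. Thus Bramson and Lebowitz \cite{BL91,BL01} proved that the density in balanced two-type annihilation on $\Z^3$ has order $t^{-3/4}$, whereas mass action predicts order $1/t$.

Physicists have detailed predictions for when segregation occurs \cite{BR86,DHT02,HWT04}, but rigorous results on the long-time decay have been confined to a few models with special structure. Haslegrave and Keevash \cite{HK} proposed the general class of \emph{dissipative} systems, in which no such structure is available. They bounded the time to equilibrium on expanders for systems in which every reaction involves a type that keeps positive density, and determined its order for balanced two-type annihilation. They also noted how little is known about the precise decay of the density for models other than coalescence.

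In this paper we determine that decay for a broad class of dissipative systems on $\Z^d$, in the regime where all densities tend to zero. Throughout, $d\ge3$, and $\gamma$ is the probability that simple random walk on $\Z^d$ never returns to its start.

\subsection{Multi-type annihilation}

We begin with a special case. Let $F$ be a graph whose vertices are called types. Particles perform independent simple random walks on $\Z^d$ at rate $1$. If a particle arrives at a site holding particles whose types are adjacent in $F$ to its own, then it annihilates with one of them, chosen uniformly. For $F=K_2$ this is two-type annihilation, and for $F=K_q$ it is the mutual annihilation model of ben-Avraham and Redner \cite{BR86}.

\begin{thm}\label{thm:annihilation}
Let $F$ be a finite vertex-transitive graph of degree $r\ge1$ with least eigenvalue $-\theta r$, and suppose that $d>4\theta$. Start with independent Poisson numbers of particles of each type at each site, with mean $\lambda$. There is $\nu>0$ such that for all sufficiently small $\lambda>0$, uniformly in $t\ge0$, the density of each type at time $t$ is
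\[\frac{1+O\bigl((t+1/\lambda)^{-\nu}\bigr)}{1/\lambda+2\gamma rt}.\]
\end{thm}

We make the following remarks on Theorem \ref{thm:annihilation}.
\begin{enumerate}[noitemsep]
\item For $F=K_q$ we have $\theta=1/(q-1)$, so the theorem covers all $q\ge3$ and $d\ge3$. At low density, this confirms the predictions of \cite{BR86} and of Deloubri\`ere, Hilhorst and T\"auber \cite{DHT02} in these dimensions.
\item The threshold $4\theta$ is the segregation dimension predicted by Hilhorst, Washenberger and T\"auber \cite{HWT04}. We do not prove the other half of their prediction, that segregation occurs when $d<4\theta$. For $F=K_2$ it is the result of Bramson and Lebowitz.
\item The same estimate holds with high probability for the empirical densities in a cube of side $(t+1/\lambda)^{1/2-\nu}$, so the types remain mixed below the diffusive scale.
\end{enumerate}

\subsection{Dissipative particle systems}

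Our general model is that of \cite{HK}, run in continuous time. There are $q$ types. A particle of type $i$ has \emph{energy} $E_i>0$ and performs simple random walk at rate $D_i>0$. Each unordered pair of types has a probability distribution on \emph{outputs}, which are finite multisets of types. A particle arriving at a site meets the particles already there in a uniformly random order, and an output is sampled at each meeting. The first time that the output differs from the meeting pair, the pair is replaced by the output and the meetings stop. We call this a \emph{reaction}. The system is \emph{dissipative} if every reaction strictly decreases the total energy. We write $\eta_t(x)\in\R^q$ for the vector of particle numbers at site $x$ and time $t$.

To write down the rate equation, let $\pi_{ij}$ be the probability that a meeting of types $i$ and $j$ is a reaction. The products of a reaction may react with each other before they separate. We therefore let $m_{ij}\in\R^q$ be the expected vector of particle numbers that finally remain when the products of such a reaction are left to evolve in an otherwise empty lattice. Writing $\be_i$ for the standard basis of $\R^q$, the \emph{rate equation} is $\phi'=Q(\phi)$, where
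\begin{equation}\label{Q}
Q(u)=\frac12\sum_{i,j}k_{ij}u_iu_j(m_{ij}-\be_i-\be_j)
\quad\text{and}\quad
k_{ij}=\frac{(D_i+D_j)\gamma\pi_{ij}}{\gamma+(1-\gamma)\pi_{ij}}.
\end{equation}

We often want to keep the types in balance. Fix a group of permutations of the types preserving the speeds and output distributions, and a family of linear functions of the particle numbers conserved by every reaction. Either may be trivial. Let $V\subseteq\R^q$ be the space of vectors fixed by the group on which these functions vanish. Then $Q(V)\subseteq V$. Moreover, for a Poisson initial configuration with mean in $V$, on a torus or on $\Z^d$, the mean density stays in $V$.

\begin{defn}
A non-negative solution $\phi$ of the rate equation with $\phi(0)\in V$ is \emph{stable} if $t\phi(t)$ tends to a limit $\phi_*$, and all eigenvalues of the restriction to $V$ of $\bm J=\bm I+Q'(\phi_*)$ have negative real part. We write $\theta$ for the largest real part of an eigenvalue of $\bm J$ on the whole of $\R^q$. We also write $\kappa=\kappa(\phi_*)$, where
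\[\kappa(u)=\max_i\frac1{E_i}\sum_jk_{ij}u_j\bigl(\|m_{ij}-\be_j\|_E-E_i\bigr)^+
\quad\text{and}\quad\|z\|_E=\sum_iE_i|z_i|.\]
\end{defn}

Thus a small imbalance between the types can grow like $t^\theta$ relative to the density. We shall see that a localised perturbation of any size grows in mass at most like $t^{\kappa}$. Our main result is as follows.

\begin{thm}\label{thm:main}
Consider any dissipative particle system on $\Z^d$, and let $\phi$ be a stable solution of its rate equation with $d>4\theta$. Start with independent Poisson numbers of particles of each type at each site, with mean vector $\lambda\phi(0)$. Write $\bar t=t+1/\lambda$. There are $C,\nu>0$ such that the estimate
\begin{equation}\label{main}
|\E\eta_t(0)-\lambda\phi(\lambda t)|\le C\,\bar t^{\,-1-\nu}
\end{equation}
holds in the following ranges.
\begin{enumerate}[(a),nosep]
\item For any fixed $A$, if $\lambda$ is sufficiently small then it holds for $0\le t\le\lambda^{-A}$.
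\item If $d>2+2\kappa$ and $\lambda$ is sufficiently small then it holds for all $t\ge0$. In particular, $t\,\E\eta_t(0)\to\phi_*$ as $t\to\infty$.
\end{enumerate}
In both cases, with probability at least $1-\bar t^{\,-10}$ the estimate also holds with $\E\eta_t(0)$ replaced by the average of $\eta_t$ over any given cube of side $\bar t^{\,1/2-\nu}$.
\end{thm}

The condition $d>4\theta$ cannot be dropped, as two-type annihilation shows. The condition on $\kappa$ is used to show that a rare atypical region cannot start a front that invades the rest of the system. We expect that some such condition is needed in (b), but we do not prove this, and ours need not be optimal. It is automatic for pure annihilation models, where unit energies give $\kappa=0$.

The \emph{classical} rate equation is obtained from \eqref{Q} by setting $\gamma=1$ and taking $m_{ij}$ to be the mean output of a single reaction. It does not depend on $d$. The next statement says that every system that is stable in the classical sense has a finite critical dimension.

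\begin{cor}\label{cor:high}
Suppose that the classical rate equation of a dissipative system has a stable solution. Then for all sufficiently large $d$, the solution of $\phi'=Q(\phi)$ with the same initial value is stable, and Theorem \ref{thm:main}(b) applies to it.
\end{cor}

\begin{proof}
The function $y(\tau)=\ee^\tau\phi(\ee^\tau-1)$ solves $y'=y+Q(y)$ on $V$, and stability says that $y$ converges to a hyperbolic sink. This property persists under small changes in the coefficients of $Q$, and the sink moves continuously. As $d\to\infty$ we have $\gamma\to1$, and the probability that the products of a reaction meet each other tends to zero. So the coefficients tend to their classical values, and $\theta$ and $\kappa$ stay bounded.
\end{proof}

\subsection{After the Big Bang}

When the initial density is not small, there is an initial period in which many-particle collisions matter (the start of the `Big Bang' discussed in \cite{HK,HLYZ}). If every type can react with itself then we can still show that mass action takes over locally, whatever the initial configuration.

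Let $p_v$ be the transition function of rate $1$ simple random walk and $\Delta$ its generator. Let $P_v$ act on $\R^q$-valued functions by convolving the $i$th coordinate with $p_{D_iv}$. Put
\[\beta=\frac1{20d^3},\qquad \delta=\frac\beta3,\qquad h(T)=T^{1-(3d-1)\beta},\qquad T^+=T+h(T).\]
Let $\Pi_T$ be $P_{h(T)}$ with its kernel set to zero beyond distance $\sqrt T$. Define
\begin{equation}\label{scheme}
u_T=\Pi_T\eta_T\qquad\text{and}\qquad \cE_T=u_{T^+}-\Pi_{T^+}\bigl(u_T+h(T)Q(u_T)\bigr).
\end{equation}
Thus $u_T$ is the local density, and $\cE_T$ is the error that it makes in one step of the standard splitting scheme for $\partial_tu_i=D_i\Delta u_i+Q_i(u)$. When $u_T$ has order $1/T$, the natural size of the reaction term is $h(T)T^{-2}$.

\begin{thm}\label{thm:bang}
Consider any dissipative particle system on $\Z^d$ with $\pi_{ii}>0$ for all $i$, from any configuration with at most one particle per site. Fix $\eps,N>0$. For all sufficiently large $T$ and each site $x$, with probability at least $1-T^{-N}$ we have
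$|u_T(x)|\le T^{-1+\eps}$ and $|\cE_T(x)|\le h(T)T^{-2-\delta}$.
\end{thm}

\subsection{Special models}

The hypotheses of Theorem \ref{thm:main} are easy to check in examples.
\begin{enumerate}[(i)]
\item \emph{Multi-type annihilation.} Take $V$ to be the constant vectors. We have $Q_i(u)=-2\gamma u_i\sum_{j\sim i}u_j$, with the solution $\phi_i(t)=(1+2\gamma rt)^{-1}$. The matrix $\bm J$ is $-1/r$ times the adjacency matrix of $F$, so it acts as $-1$ on $V$. As $\kappa=0$, Theorem \ref{thm:annihilation} follows.
\item \emph{Dimerisation}: $A+A\to B$ and $B+B\to\varnothing$, with any speeds and any positive reaction probabilities. Take $V=\R^2$. Every solution with $\phi_A(0)>0$ is stable, with eigenvalues $-1$ and $-(1+2k_{BB}/k_{AA})^{1/2}$. Here $\kappa=E_B/E_A$, which we may choose to be small, so Theorem \ref{thm:main}(b) applies for all $d\ge3$.
\item \emph{Cyclic predation}: $A_i+A_{i+1}\to A_i$, with equal speeds and indices modulo $q\ge3$. With $V$ the constant vectors, $-\bm J$ is a cyclic permutation matrix and $\kappa=1$, so Theorem \ref{thm:main}(b) applies for $d\ge5$.
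\end{enumerate}

\subsection{Comparison with previous results}

Exact long-time asymptotics were obtained for coalescence by Bramson and Griffeath \cite{BG80} and for one-type annihilation by Arratia \cite{Arr81}, using duality. Van den Berg and Kesten \cite{BK00,BK02} treated randomly coalescing walks by deriving an approximate rate equation for the density, and Hermon, Li, Yao and Zhang \cite{HLYZ} treated coalescence on more general graphs. For two-type annihilation there are the results of \cite{BL91,BL01} for equal speeds, the lower bounds of \cite{CRS18,JJLS} for unequal speeds, and the recent work of Bou-Rabee and Panagiotis \cite{BP26} in which one type is stationary. These results do not require a small initial density, but each relies on the particular reaction. We know of no earlier rigorous result giving the long-time decay for general reaction rules, or for mutual annihilation of $q\ge3$ types in $d\ge3$.

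Smoluchowski's equations have also been derived from coagulating or annihilating Brownian particles in a low density limit, by Lang and Nguyen \cite{LN80}, Sznitman \cite{Szn87}, and Hammond and Rezakhanlou \cite{HR07}. In our notation, these results concern times $t=O(1/\lambda)$ as $\lambda\to0$. Segregation cannot be seen on that time scale. In Theorem \ref{thm:main}(b) we fix $\lambda$ and let $t\to\infty$.

\subsection{Methods and organisation}

In Part I we prove a Kinetic Lemma: if the density on scale $\sqrt T$ is not much more than $1/T$, then the error $\cE_T$ is small. The first difficulty is that reactions change the speeds of particles, so matter could concentrate on small scales. We split the energy into tokens, each of which follows a random walk whose speed we treat as adversarial. Such walks can be more concentrated than simple random walk (see \cite{AZ16,GPZ14}), but a supermartingale shows that they stay just diffuse enough for collisions to be rare. This step has an analogue in the regularity theory of quadratic reaction--diffusion equations \cite{FMT20}. It follows that a local change affects only boundedly many tokens over a long period, which replaces the single tracer available for two-type annihilation \cite{CRS18}.

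In Part II we iterate the Kinetic Lemma. An error made at time $s$ is amplified by a factor $(t/s)^\theta$ by time $t$, but it is also averaged over $(t/s)^{d/2}$ nearly independent regions. This gives the condition $d>4\theta$ and proves (a). It cannot prove (b), since the Kinetic Lemma fails on a positive proportion of space at every scale. We show that such defects can be removed by resampling a bounded number of balls, and that the true system then approaches the repaired one. Dissipation is what makes this comparison work for defects of any size. The induction on scales, with surgery on rare defects, follows the general strategy of Bricmont and Kupiainen \cite{BK91} and Sznitman and Zeitouni \cite{SZ06} for motion in random environments.

\subsection{Notation}

We write $B(x,r)$ for the Euclidean ball. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every fixed $N$. An event holds \emph{with overwhelming probability} (wop) if its failure probability is negligible, and it holds \emph{wop on $\cG$} if the probability that it fails while $\cG$ holds is negligible. We freely take union bounds over polynomially many such events. Our random variables have polynomially bounded moments, so negligible events can be ignored in expectations, and wop in conditional expectations by Markov's inequality. The truncation in $\Pi_T$ also has negligible effect; it serves only to make $u_T$ depend locally on $\eta_T$.

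We fix a sufficiently small $\eps>0$. We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le T^{C\eps}Y$ for large $T$, where $C$ depends only on $d$ and the system. This absorbs all constants and powers of $\log T$, even those depending on $\eps$ or $N$. We use standard heat kernel and Green function estimates (see \cite{LL10}) without comment, and we omit rounding where it is unimportant.

\part{The local law}

In this part we work on the torus $(\Z/n\Z)^d$, where $n\ge T$ and $n$ is at most a fixed power of $T$. The initial configuration is either Poisson with mean at most one particle per site, or deterministic with at most one particle per site. We allow the reactions to be switched on only at some deterministic time in $[0,T]$.

Let $\cS_T$ be the event that, at some time in $[0,T/2]$, every ball of radius $\sqrt T$ contains at most $T^{d/2-1+\eps}$ particles. Our goal is the following.

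\newtheorem*{kin}{Kinetic Lemma}
\begin{kin}
If $\eps$ is sufficiently small then wop on $\cS_T$ we have $\|u_T\|_\infty\lesssim1/T$ and $\|\cE_T\|_\infty\le h(T)T^{-2-\delta}$.
\end{kin}

We construct the process in Section \ref{sec:tokens}, control its small scales in Section \ref{sec:spread}, and prove the Kinetic Lemma in Section \ref{sec:kinetic}. We deduce Theorem \ref{thm:bang} in Section \ref{sec:bang}.

\section{Tokens}\label{sec:tokens}

A dissipative system has only finitely many possible reactions. By rational approximation of the energies, there are positive integers $M_i$ whose total is strictly decreased by every reaction. Let $M=\max M_i$. We regard a particle of type $i$ as made of $M_i$ \emph{tokens}.

Each initial token has an independent uniform label in $[0,1]$ and an independent Poisson clock of rate $\max D_i$, whose rings carry independent marks. A particle follows the clock of its token with the least label. At each ring the mark decides whether it jumps, the direction, and the order and outputs of any meetings. In a reaction, the tokens of the inputs are dealt to the products in order of their labels, and the rest are destroyed. Thus \emph{every reaction destroys a token, and tokens are never created}.

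We write $\omega_x$ for the particles starting at $x$ together with their labels and clocks. The $\omega_x$ are independent. We write $\cF_t$ for the information up to time $t$.

Given a set of particles at some time, we can delete the others and continue with the same clocks. We call this the \emph{isolated evolution} of the set, or the \emph{free path} in the case of one particle. Two tokens or paths \emph{touch} if they are at the same site, possibly at the instant of a jump before any reaction. The isolated evolutions of disjoint sets are independent, and until they touch their union is the isolated evolution of the union.

Until it is destroyed, a token follows a simple random walk with a bounded, adapted jump rate. So wop, up to time $4T$,
\begin{equation}\label{move}
\text{every token moves at most }(1+\sqrt v)\log^2T\text{ in every time interval of length }v.
\end{equation}
The same holds in each isolated evolution that we consider. In particular no token feels the torus, and we may use estimates for walks on $\Z^d$, stopping if \eqref{move} fails. While two tokens follow different clocks, their difference is a time-changed simple random walk. If they start at distance $\ell>r$, and follow different clocks until they are within distance $r$, then
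\begin{equation}\label{hit}
\prob{\text{they come within distance }r}\le C\bigl((r+1)/\ell\bigr)^{d-2}.
\end{equation}

Our first lemma is a crude bound on the range of dependence. It defines the process on $\Z^d$, as the limit of finite systems, and lets us pass between $\Z^d$ and large tori.

\begin{lem}\label{lem:crude}
Consider two systems, each on a torus of any side at least $T^{d+4}$ or with finitely many particles on $\Z^d$, that use the same $\omega_y$ for $y\in B(x,T^{d+3})$. Then wop they have the same particles and tokens in $B(x,T)$ up to time $T$.
\end{lem}

\begin{proof}
In each system, wop every token visiting $B(x,T^{d+3})$ by time $T$ stays within distance $T$ of its start until then. Also wop every ball of radius $3T$ centred in $B(x,T^{d+3})$ starts with at most $T^{d+1}$ tokens, whose clocks ring at most $\log^2T$ times in each subinterval of $[0,T]$ of length $T^{-d-1}$.

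Declare the sites outside $B(x,T^{d+3})$ spoilt, and let a site become spoilt when a particle of either system jumps to it from a spoilt site. The systems agree on unspoilt sites. The spoilt region advances by at most $2\log^2T$ in each interval of length $T^{-d-1}$, so it does not reach $B(x,T)$.
\end{proof}

The next lemma shows that a small isolated group of particles soon disperses.

\begin{lem}\label{lem:disperse}
Consider a system of $m$ tokens on $\Z^d$, and let $r,v\ge1$. The probability that two particles are within distance $r$ at some time after $v$ is at most $Cm^4r^dv^{-1/2}$.
\end{lem}

\begin{proof}
There are at most $m$ reactions. At time $0$ and after each reaction, consider the free paths of the particles then present. Any two of them are within distance $r$ at some time more than $v'=v/(m+2)$ later with probability at most $Cr^d/\sqrt{v'}$. If none of these at most $(m+1)m^2$ events occurs, then each reaction comes within time $v'$ of the previous one or of the start. Moreover, from time $v'$ after the last reaction, all particles stay more than $r$ apart.
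\end{proof}

\section{Spreading out}\label{sec:spread}

In this section we show that the coarse bound in $\cS_T$ soon holds on all scales, and we bound the effect of a local change. We start with a test function that works for all speeds at once. The point is that its exponent is strictly greater than $d-2$.

\begin{lem}\label{lem:super}
There are $\alpha\in(0,1/2]$ and $C$ such that for each $r\ge1$ there is a positive function $\psi(v,x)$ on $[0,\infty)\times\Z^d$ with $\partial_v\psi\ge D_i\Delta\psi$ for all $i$, with $\psi(0,x)\ge1$ for $|x|\le r$, and with $\psi(v,x)\le C(r/\sqrt v)^{d-2+\alpha}$.
\end{lem}

\begin{proof}
Let $G_w=\int_w^\infty p_v\,dv$, so that $\partial_wG_w=\Delta G_w=-p_w$. This is the convolution of $p_w$ with the Green function. Hence for $w\ge1$ and neighbouring sites $x,y$ we have
\[G_w(x)=\Theta\bigl((w+|x|^2)^{1-d/2}\bigr)\quad\text{and}\quad |G_w(y)/G_w(x)-1|\le C(w+|x|^2)^{-1/2}.\]
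Put $\zeta=2\alpha/(d-2)$, $\Psi(w,x)=w^{\alpha/2}G_w(x)^{1+\zeta}$ and $c=\frac12\min D_i$. Using $(1+z)^{1+\zeta}\le1+(1+\zeta)z+\zeta z^2$ for $z\ge-1$, we find
\[\frac{c\,\partial_w\Psi-D_i\Delta\Psi}{\Psi}\ge\frac{c\alpha}{2w}+\frac{c\,p_w(x)}{G_w(x)}-\frac{C\alpha}{w+|x|^2}.\]
The first term dominates the last when $|x|^2\ge C'w$, where $C'$ does not depend on $\alpha$. When $|x|^2<C'w$ the second term is $\Omega(1/w)$, so it dominates the last if $\alpha$ is small. We take $\psi(v,x)$ to be a suitable constant multiple of $r^{d-2+\alpha}\Psi(r^2+cv,x)$.
\end{proof}

By \eqref{move}, wop on $\cS_T$ every ball of radius $\sqrt T$ contains at most $T^{d/2-1+\eps}(\log T)^{O(1)}$ tokens throughout $[T/2,3T]$. We now obtain Poisson-type tails in smaller balls, whatever the reactions do. Let $r_*=T^{\alpha/8d}$.

\begin{lem}\label{lem:weak}
For any $N$ there is $K_0$ such that on $\cS_T$, except with probability $T^{-N}$, the following hold at all times in $[3T/4,3T]$.
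\begin{enumerate}[(i),nosep]
\item Each ball of radius $r\in[r_*,\sqrt T]$ has at most $T^{2\eps}\bigl(1+r^{d-2}(r/\sqrt T)^\alpha\bigr)$ tokens.
\item Each ball of radius $r_*^2$ has at most $K_0$ tokens.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{move}, after doubling the radii it suffices to consider a fixed ball $B(x,r)$ and an integer time $t$. We need only count tokens within distance $\sqrt T\log^3T$ of $x$ at time $T/2$. Write $X_a(v)$ for the position of token $a$. For $b>0$ and $v\in[T/2,t]$, consider the product
\[\prod_a\bigl(1+b\,\psi(t-v,X_a(v)-x)\bigr)^{1/M}\]
over the surviving counted tokens.

This is a supermartingale. Indeed, a particle containing $j\le M$ counted tokens contributes the factor $(1+b\psi)^{j/M}$. This is a concave non-decreasing function of $\psi$, so it satisfies the same differential inequalities as $\psi$. A reaction can only remove factors, all of which are at least $1$.

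The initial value is at most $\ee^{b\mu}$, where $\mu=T^{3\eps/2}r^{d-2}(r/\sqrt T)^\alpha$. So the ball has at least $K$ counted tokens at time $t$ with probability at most $(1+b)^{-K/M}\ee^{b\mu}$. Taking $b=1$ gives (i). For (ii) we have $\mu\le T^{-\alpha/5}$, and we take $b=1/\mu$.
\end{proof}

Next we compare $\eta$ with a second system $\eta'$ on the same torus, which shares some tokens and clocks with $\eta$ and has independent clocks otherwise. We assume only that $\eta'$ has polynomially many tokens. A set $W$ of sites \emph{covers the damage} at time $t$ if outside $W$ the two systems have the same particles, made of the same tokens with the same future clocks. Let $C_0=8/\alpha$ and $H_0=T^{1-C_0\eps}$.

\begin{lem}\label{lem:damage}(Damage Lemma)
For any $N$ there is $K$ with the following property. Let $t\in[3T/4,2T]$, let $W$ be an $\cF_t$-measurable set covering the damage at time $t$, and let $w$ be the number of tokens of the two systems in $W$ at that time. On the event that $\eta$ satisfies $\cS_T$, except with probability $T^{-N}$, throughout $[t,t+H_0]$
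\begin{enumerate}[(i),nosep]
\item the systems differ in at most $Kw$ particles,
\item the $\sqrt T$-neighbourhood of $W$ covers the damage, and
\item the tokens that were in $W$ at time $t$ take part in at most $Kw$ reactions.
\end{enumerate}
\end{lem}

\begin{proof}
We stop if \eqref{move} fails for either system or the bounds of Lemma \ref{lem:weak} (with $N+1$ for $N$) fail for $\eta$. At time $t$ we \emph{taint} the tokens of both systems in $W$.

A \emph{contact} occurs when a tainted token of either system touches an untainted token, say at site $z$. We call one such tainted token the \emph{source}. Before any reaction takes place, we taint, in both systems, every untainted token that can be reached from $z$ by steps of length at most $r_*$ through untainted tokens. By Lemma \ref{lem:weak}(ii), there are at most $K_0$ of these in each system. The source and the newly tainted tokens are the \emph{participants} of the contact. By induction, untainted tokens never share a site with tainted ones, and they form the same particles in both systems.

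Just after a contact, each participant is more than $r_*$ from every untainted token. The untainted tokens all belong to $\eta$, and follow different clocks from the tainted ones. We sum \eqref{hit} over dyadic distances between $r_*$ and $\sqrt{H_0}\log^3T$, using Lemma \ref{lem:weak}(i). This shows that a given participant is the source of a later contact with conditional probability at most
\[CT^{2\eps}\bigl(r_*^{-1}+(H_0/T)^{\alpha/2}\log^3T\bigr)\le T^{-\eps}.\]

Let the parent of a contact be the last earlier contact in which its source participated, if there is one. This defines a forest with at most $w$ roots. Each contact has at most $2K_0+1$ children, and its conditional expected number of children is at most $(2K_0+1)T^{-\eps}$. As $w$ is polynomially bounded, there is a constant $m$ such that the forest has depth at most $m$ except with probability $T^{-N-1}$.

In that case at most $Kw$ tokens are tainted, for a suitable $K$, which gives (i). Each is joined to $W$ by $O(m)$ pieces of token trajectories and $O(mK_0)$ steps of length at most $r_*$, which gives (ii). Each reaction in (iii) destroys a tainted token, which gives (iii).
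\end{proof}

We give three applications. First, as tokens rarely change speed, we can improve Lemma \ref{lem:weak} to an essentially optimal bound.

\begin{lem}\label{lem:regular}
Wop on $\cS_T$, at all times in $[7T/8,2T]$ every ball of radius $T^{1/d}$ contains $\tO(1)$ tokens.
\end{lem}

\begin{proof}
Fix $N$, a site $x$ and an integer time $t$. Apply Lemma \ref{lem:damage}(iii) with $\eta'=\eta$ and $W$ a single site. Except with probability $T^{-N}$, each token takes part in at most some constant number $K$ of reactions during $[t-H_0,t]$.

Let $J=\lceil K/\eps\rceil$ and $v_j=H_0\Lambda^{-j}$, where $\Lambda\le T^{1/J}$ is chosen so that $v_J=T^{2/d}$. By \eqref{move}, a token that visits $B(x,T^{1/d})$ during $[t,t+1]$ lies in $B_j=B(x,3\sqrt{v_j}\log^2T)$ at time $t-v_j$ for each $0\le j\le J$.

Fix a set $I\subseteq\{1,\dots,J\}$ of size $K$. Let $Z_j$ count the tokens that lie in $B_i$ at time $t-v_i$ for all $i\le j$, and take part in no reaction during $(t-v_{i-1},t-v_i]$ for all $1\le i\le j$ with $i\notin I$. Then $Z_j\le Z_{j-1}$. If $j\notin I$ then the tokens counted by $Z_j$ follow free paths from time $t-v_{j-1}$. These paths are conditionally independent for different particles, and each ends in $B_j$ with probability $O(\Lambda^{-d/2}\log^{2d}T)$. By the Chernoff bound, wop
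\[Z_j\le(1+\Lambda^{-d/2}Z_{j-1})\log^{3d}T\qquad\text{for }j\notin I.\]
Now $Z_0\lesssim T^{d/2-1}$, $\Lambda^K\le T^\eps$ and $\Lambda^{Jd/2}=H_0^{d/2}/T$, so $Z_J\lesssim1$. We conclude by summing over the boundedly many choices of $I$.
\end{proof}

In particular, at these times, for any site $z$ and $1\le\ell\le L$, the token positions $X_a$ satisfy
\begin{equation}\label{potential}
\sum_{a:\ \ell\le|X_a-z|\le L}|X_a-z|^{2-d}\lesssim\ell^{-1}+L^2/T.
\end{equation}

The second application is a concentration inequality. We write $\langle f,\eta\rangle=\sum_xf(x)\cdot\eta(x)$.

\begin{lem}\label{lem:conc}
Let $t\in[3T/4,2T]$ and $t'\in[t,t+H_0]$, and let $f$ be supported in a ball of radius $\sqrt T$. Then wop on $\cS_T$ we have
$\langle f,\eta_{t'}\rangle-\E(\langle f,\eta_{t'}\rangle\mid\cF_t)=\tO(T^{(d-2)/4}\|f\|_\infty)$.
\end{lem}

\begin{proof}
Given $\cF_t$, the variable $Y=\langle f,\eta_{t'}\rangle$ is a function of the independent future clocks of the tokens. Let $Y_a$ be its value when the future clock of token $a$ is resampled. Reveal the clocks one at a time, and apply the inequalities of Burkholder and Minkowski to the resulting martingale. In terms of conditional $L^p$ norms, for $p\ge2$ we obtain
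\[\|Y-\E(Y\mid\cF_t)\|_p^2\le C_p\sum_a\|Y-Y_a\|_p^2.\]
By the Damage Lemma, wop $|Y-Y_a|\lesssim\|f\|_\infty$ for all $a$. Also wop $Y=Y_a$ unless $a$ is one of the $\tO(T^{d/2-1})$ tokens within distance $\sqrt T$ of the ball at time $t$. The result follows from Markov's inequality with $p$ large.
\end{proof}

The third application is that influence spreads diffusively. It is important that only one of the two systems is assumed to be sparse.

\begin{lem}\label{lem:local}
Let $s\le t$, with $t$ at most a fixed power of $s$. Obtain $\eta'$ from $\eta$ by resampling $\omega_y$ for all $y$ in some set $S$. Wop on the event that $\eta$ satisfies $\cS_T$ for all $T\in[s,t]$, the systems agree up to time $2t$ at all sites further than $s^{d+3}+t^{1/2+2C_0\eps}$ from $S$. If reactions are switched on at time $s$ then the term $s^{d+3}$ can be omitted.
\end{lem}

\begin{proof}
Up to time $s$ the damage is covered by the $s^{d+3}$-neighbourhood of $S$, by Lemma \ref{lem:crude}. If there are no reactions before time $s$, then by \eqref{move} the $\sqrt s\log^3s$-neighbourhood suffices. Over each later interval $[T,2T]$, applying the Damage Lemma $T^{C_0\eps}$ times shows that the radius grows by $O(T^{1/2+C_0\eps})$.
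\end{proof}

\section{One step of the rate equation}\label{sec:kinetic}

In this section we prove the Kinetic Lemma. All statements are made wop on $\cS_T$. Fix a site $x$ and put
\[\xi=T^\beta,\qquad h=h(T)=T\xi^{1-3d},\qquad\sigma=h/\xi,\qquad H=h\xi,\qquad B_*=B(x,\sqrt h\log^3T).\]
We divide $[T,T^+]$ into $\xi$ \emph{rounds} of length $\sigma$. As $\eps$ is small, we have $3H\le H_0$. We write $\E_*$ for expectation conditional on $\cF_{T-2H}$.

We will show that at the start of each round the particles are well separated and evenly spread, and that during the round they interact essentially in isolated pairs. Call a particle \emph{crowded} if there is another particle within distance $\xi^{4d}$.

\begin{lem}\label{lem:crowded}
At any given time $t\in[T-H,T^+]$, the number of crowded particles in a given ball of radius $r\ge\sqrt\sigma$ has $\E_*$-expectation $\tO(\xi^{-4d}r^d/T)$.
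\end{lem}

\begin{proof}
At time $t-T^{1/d}$, join any two particles within distance $T^{1/2d}\log^3T$. By Lemma \ref{lem:regular}, each component has $\tO(1)$ tokens. By \eqref{move}, the isolated evolutions of different components stay more than $\xi^{4d}$ apart until time $t$. By Lemma \ref{lem:disperse}, a component gives rise to a crowded particle at time $t$ with probability $\tO(\xi^{4d^2}T^{-1/2d})=\tO(\xi^{-4d})$. Only $\tO(r^d/T)$ components can reach the ball.
\end{proof}

Suppose that a particle is uncrowded at a time in $[T-H,T^+]$, and let $0\le r\le\xi$ and $\sigma/\xi\le v\le2H$. Consider the event that within time $v$ its free path comes within distance $r$ of another free path, or of a token in the isolated evolution of some given set of other particles. By \eqref{hit} and \eqref{potential}, and since $\xi^{-4d}\le v/T$, this event has conditional probability
\begin{equation}\label{rare}
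\tO\bigl((r+1)^dv/T\bigr).
\end{equation}

Let $w=P_H\E_*\eta_{T-H}$. Lemma \ref{lem:regular} and the gradient bound for the heat kernel give
\begin{equation}\label{w}
\|w\|_\infty\lesssim1/T\qquad\text{and}\qquad|w(y)-w(x)|\lesssim|y-x|/(T\sqrt H).
\end{equation}

\begin{lem}\label{lem:flat}
Fix $t\in[T,T^+]$ and a constant $C$. For all $y\in B_*$ and $v\in[\sigma/\xi,Ch]$ we have
$(p_v*\eta_t)(y)=w(x)+\tO(T^{-1}\xi^{-1/2})$.
\end{lem}

\begin{proof}
By continuity in $v$, it suffices to consider polynomially many pairs $(y,v)$. By Lemma \ref{lem:conc}, replacing the left side by its $\E_*$-expectation costs $\tO(T^{(d-2)/4}v^{-d/2})=\tO(T^{-1}\xi^{-1})$.

Now replace the particles at time $T-H$ by their free paths. Only $\tO(H^{d/2}/T)$ particles are close enough to matter. By Lemma \ref{lem:crowded} and \eqref{rare}, an expected number $\tO(H^{d/2+1}/T^2)$ of these touch another particle by time $t$. Each of them changes the sum by $O(v^{-d/2})$. As $H/v\le\xi^3$ and $H/T=\xi^{2-3d}$, the total cost is $\tO(T^{-1}\xi^{2-3d/2})=\tO(T^{-1}\xi^{-1})$. The expectation for free paths is $(p_v*P_{t-T}w)(y)$, and we conclude by \eqref{w}.
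\end{proof}

Consider a round $[t,t+\sigma]$. Fix a type $l$ and a test function $g(y)=p_v(x-y)\be_l$ with $v=\Theta(h)$. Then $\|g\|_\infty=O(h^{-d/2})$, the gradient of $g$ is $O(h^{-(d+1)/2})$, and particles starting the round outside $B_*$ make a negligible contribution below.

For a particle $a$ at time $t$, let $X_a$ be the sum of $g_i(y)/M_i$ over its tokens that survive to time $t+\sigma$. Here $i$ and $y$ are the type and position of the particle then containing the token. Thus $\sum_aX_a=\langle g,\eta_{t+\sigma}\rangle$. Define $X_a^a$ and $X_a^{ab}$ in the same way from the isolated evolutions of $\{a\}$ and $\{a,b\}$. The next lemma reduces the round to two-particle problems.

\begin{lem}\label{lem:pairs}
Let $Y_a=X_a-X_a^a-\sum_{b\ne a}(X_a^{ab}-X_a^a)$. Then $\E_*\sum_a|Y_a|\lesssim\sigma T^{-2}\xi^{-1}$. Also, each free path touches $\tO(1)$ others during the round.
\end{lem}

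\begin{proof}
We condition on $\cF_t$ and measure time from the start of the round. By \eqref{move}, a free path can touch a given trajectory during $[j,j+1]$ only if it is within distance $O(\log^2T)$ of it at time $j$. Given the free path of $a$, the other free paths touch it independently. By Lemma \ref{lem:regular}, their probabilities of doing so sum to $\sum_{j\le\sigma}\tO((1+j)^{-d/2}+1/T)=\tO(1)$. This proves the second statement, and shows that $|Y_a|\lesssim h^{-d/2}$.

There are $\tO(h^{d/2}/T)$ particles in $B_*$, and Lemma \ref{lem:crowded} deals with the crowded ones. So it suffices to prove that $\prob{Y_a\ne0}\lesssim\sigma/(\xi T)$ for each uncrowded $a$, up to further terms whose sum over $a\in B_*$ has $\E_*$-expectation $\tO(h^{d/2}\sigma/(\xi T^2))$.

Let $\eta^{-a}$ be the isolated evolution of all particles except $a$, and define $\eta^{-ab}$ similarly. Call $b\ne a$ \emph{disturbed} if during the round its free path comes within distance $\xi$ of a token of $\eta^{-ab}$, or of the free path of a particle other than $a$ and $b$. If $b$ is undisturbed then $\eta^{-a}$ is the union of $\eta^{-ab}$ and the free path of $b$. Let $\tau$ be the first time that the free path of $a$ touches a token of $\eta^{-a}$ or another free path. We exclude three events.

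The first is $\tau\le\sigma/\xi$. By \eqref{rare} it has probability $\tO(\sigma/(\xi T))$.

The second is that during $[\sigma/\xi,\sigma]$ the free path of $a$ touches the free path of a disturbed particle, or a token of $\eta^{-a}$ that came from one. These trajectories, and the set of disturbed particles, are independent of the free path of $a$. Each trajectory is touched with conditional probability $\tO(\sigma(\sigma/\xi)^{-d/2})$. Only particles starting within distance $\sqrt\sigma\log^3T$ of $a$ matter. If $n_a$ of these are crowded, then by \eqref{rare} the expected number that are disturbed is at most $n_a+\tO(\sigma^{d/2}T^{-1}\xi^d\sigma/T)$. As $\sigma/T=\xi^{-3d}$, the second event has probability
\[\tO\bigl(\xi^{-3d/2}\sigma/T+\xi^{d/2}\sigma^{1-d/2}n_a\bigr).\]
By Lemma \ref{lem:crowded} we have $\E_*\sum_{a\in B_*}n_a\lesssim(\sigma^{d/2}/T)\,\xi^{-4d}h^{d/2}/T$, so both terms are acceptable.

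If $\tau\le\sigma$ and neither event occurs, then at time $\tau$ the particle $a$ touches some $b$ that has so far stayed more than $\xi$ from $\eta^{-ab}$. The third event is that this happens, and later in the round a token of $\eta^{-ab}$ touches the free path of $a$ or the isolated evolution of $\{a,b\}$. At the stopping time $\tau$, the configuration $\eta^{-ab}$ is part of the true configuration, so \eqref{potential} applies to it. By \eqref{hit} and \eqref{rare}, the third event has probability $\tO\bigl((\sigma/T)(\xi^{-1}+\sigma/T)\bigr)$.

Suppose that none of the three events occurs. If $\tau>\sigma$ then $X_a=X_a^a=X_a^{ab}$ for all $b$. Otherwise the free path of $a$ touches that of just one particle $b$, and $\{a,b\}$ evolves in the true system as it does in isolation. In both cases $Y_a=0$.
\end{proof}

\begin{proof}[Proof of the Kinetic Lemma]
The bound on $u_T$ follows from Lemma \ref{lem:regular}. We claim that for each round and each test function $g$ as above,
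\begin{equation}\label{round}
\E_*\bigl(\langle g,\eta_{t+\sigma}\rangle-\langle P_\sigma g,\eta_t\rangle\bigr)=\sigma Q_l(w(x))+\tO(\sigma T^{-2}\xi^{-1/2}).
\end{equation}
We have $\E(\sum_aX_a^a\mid\cF_t)=\langle P_\sigma g,\eta_t\rangle$. So by Lemma \ref{lem:pairs} we need to estimate
\[\frac12\sum_a\sum_{b\ne a}Z_{ab},\qquad\text{where }Z_{ab}=X_a^{ab}+X_b^{ab}-X_a^a-X_b^b.\]
Now $Z_{ab}=0$ unless the two free paths touch. By Lemmas \ref{lem:crowded} and \ref{lem:pairs}, we may therefore restrict to uncrowded $a\in B_*$. Fix such an $a$, of type $i$ at position $x_a$, and condition on $\cF_t$.

Let $f_b(s)$ be the probability that the free paths of $a$ and $b$ touch within time $s$. If $b$ has type $j$ and position $x_b$, and $U=(D_i+D_j)s$, then decomposing at the last time they are together gives
\[f_b(s)=p_U(x_b-x_a)+\int_0^Up_v(x_b-x_a)\gamma_{U-v}\,dv.\]
Here $\gamma_v=\gamma+O((1+v)^{-1/2})$ is the probability that a walk from a neighbour of the origin avoids the origin for time $v$. We sum over $b\ne a$ of type $j$. As $a$ is uncrowded, the range $v\le\sigma/\xi$ contributes $\tO(\sigma/(\xi T))$ by \eqref{potential}. For larger $v$ we use Lemma \ref{lem:flat}, noting that the missing term $b=a$ would contribute only $O((\sigma/\xi)^{-1/2})$. Hence for $s\in[\sigma/2,\sigma]$,
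\begin{equation}\label{flux}
\sum_{b\ne a\text{ of type }j}f_b(s)=\gamma(D_i+D_j)s\,w_j(x)+\tO(\sigma T^{-1}\xi^{-1/2}).
\end{equation}

If the free paths touch then all tokens involved in $Z_{ab}$ stay within $\tO(\sqrt\sigma)$ of $x_a$. In that case $Z_{ab}=g(x_a)\cdot N_{ab}+\tO(h^{-d/2}\xi^{-1/2})$, where $N_{ab}$ is the change over the round in the vector of particle numbers of the isolated pair.

The first touch is a meeting, since $x_a\ne x_b$. After a meeting with no reaction, the two particles meet again with probability $1-\gamma$. So if the pair were left to evolve for ever on $\Z^d$ after its first meeting, the expected change would be
\[\frac{\pi_{ij}}{\gamma+(1-\gamma)\pi_{ij}}(m_{ij}-\be_i-\be_j).\]
By Lemma \ref{lem:disperse}, this is within $O((\sigma/\xi)^{-1/2})$ of the conditional mean of $N_{ab}$, provided that the first meeting occurs by time $\sigma-\sigma/\xi$. Applying \eqref{flux} with $s=\sigma$ and $s=\sigma-\sigma/\xi$, we obtain
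\[\sum_{b\ne a}\E(Z_{ab}\mid\cF_t)=\sigma\sum_jk_{ij}w_j(x)\,g(x_a)\cdot(m_{ij}-\be_i-\be_j)+\tO(h^{-d/2}\sigma T^{-1}\xi^{-1/2}).\]
By Lemma \ref{lem:flat}, the sum of $g(x_a)$ over all $a$ of type $i$ is $w_i(x)\be_l+\tO(T^{-1}\xi^{-1/2})$. By Lemma \ref{lem:crowded}, omitting the crowded particles does not affect this in expectation. This proves \eqref{round}.

Finally, in the round ending at time $t+\sigma$ we choose $v=D_l\bigl(h(T^+)+T^+-t-\sigma\bigr)$. Then the left sides of \eqref{round} telescope, giving
\[\E_*\bigl(u_{T^+}-\Pi_{T^+}u_T\bigr)(x)=hQ(w(x))+\tO(hT^{-2}\xi^{-1/2}).\]
By Lemma \ref{lem:conc} we can remove $\E_*$ at a cost of $\tO(T^{(d-2)/4}h^{-d/2})$, which is smaller than the error term by the choice of $\beta$. By Lemma \ref{lem:flat} we have $(\Pi_{T^+}Q(u_T))(x)=Q(w(x))+\tO(T^{-2}\xi^{-1/2})$. Therefore $|\cE_T(x)|\lesssim hT^{-2-\beta/2}$, which suffices when $\eps$ is small.
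\end{proof}

\section{Arbitrary starting configurations}\label{sec:bang}

To prove Theorem \ref{thm:bang} it remains to verify $\cS_T$. We use an observation from \cite{HK}: many disjoint pairs of meeting free paths force many reactions.

\begin{proof}[Proof of Theorem \ref{thm:bang}]
By Lemma \ref{lem:crude} we may work on a torus. By the Kinetic Lemma it suffices to show that $\cS_T$ holds wop, for every small $\eps$. Let $\ell=T^{1/2-\eps/3}$.

Consider a group of $m=c\ell^{d-2}$ particles of the same type $i$ in a cube of side $\ell$, where $c$ is a small constant. Say that two of their free paths \emph{collide} if one jumps onto the other during $[\ell^2,2\ell^2]$. A given pair collides with probability $\Theta(\ell^{2-d})$. Conditioning on the common path shows that two overlapping pairs both collide with probability $O(\ell^{4-2d})$. Call a collision \emph{fresh} if it is the first within the group for both paths. The expected number of fresh collisions is $\Omega(m^2\ell^{2-d})-O(m^3\ell^{4-2d})=\Omega(m)$.

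At a fresh collision, either one of the two particles has already reacted in the true system, or one of them now reacts with conditional probability at least $\pi_{ii}$. So in expectation $\Omega(m)$ members of the group react within time $2\ell^2$, whatever the other particles do.

Now fix $x$ and let $N_j$ count the tokens in $B(x,2\sqrt T-2j\ell\log^3T)$ at time $2j\ell^2$. Let $N_j'$ count those in the concentric ball of radius smaller by $\ell\log^3T$. By \eqref{move}, we have $N_{j+1}\le N_j'\le N_j$. We can arrange the particles of the smaller ball into disjoint groups as above, leaving out at most $N_*=O(T^{d/2}\ell^{-2})$ tokens. Each of their reactions in the next period of length $2\ell^2$ destroys a token counted by $N_j$. So the conditional mean of $N_{j+1}$ is at most $N_j-c'(N_j'-N_*)$ for some constant $c'>0$.

If $N_j\ge4N_*$, then considering the cases $N_j'\le N_j/2$ and $N_j'>N_j/2$ shows that this conditional mean is at most $(1-c'')N_j$ for some $c''>0$. Hence wop $N_j<4N_*\le T^{d/2-1+\eps}$ when $j=\log^2T$. At that stage the time is less than $T/2$ and the radius is more than $\sqrt T$. A union bound over $x$ completes the proof.
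\end{proof}

\part{All times}

In this part we prove Theorem \ref{thm:main}. Poisson configurations are stationary for independent walks, so we may start the walks at time $0$ and switch the reactions on at time $t_0=1/\lambda$. Time is then measured by the variable $\bar t$ of the theorem. Let $t_{k+1}=t_k^+$, and write $h_k$, $u_k$, $\Pi_k$ and $\cE_k$ for $h(t_k)$, $u_{t_k}$, $\Pi_{t_k}$ and $\cE_{t_k}$. Put $\phi_k=\lambda\phi(\lambda t_k-1)\in V$. Then
\begin{equation}\label{ode}
|\phi_k|=O(1/t_k),\qquad\phi_{k+1}=\phi_k+h_kQ(\phi_k)+O(h_k^2t_k^{-3}),\qquad t_k\phi_k\to\phi_*\text{ as }t_k/t_0\to\infty.
\end{equation}

We choose constants in the following order. Take $\mu\in(0,\delta/2)$, with $\kappa<d/2-1-\mu$ in case (b). Take $0<\nu\le\mu/10d$ such that $\theta<d/4-3\nu$ and the eigenvalues of $\bm J$ on $V$ have real part less than $-3\nu$. Take $\eps$ sufficiently small in terms of $\nu$. Finally let
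\[A_1=\lceil3d(d+4)/\nu\rceil,\qquad A_2=16(d+4)A_1,\qquad A\ge A_1A_2.\]
Given a scale $s\ge t_0$, we study times up to $s^A$ on the torus of side $n=\lceil s^{A(d+9)}\rceil$. Part I applies to every $T\in[s,s^A]$, and `wop' has the same meaning for all these $T$. In the notation $\lesssim$, we take $T$ to be the time under consideration.

A site $x$ is \emph{good} at time $t_k$ if $|u_k(x)-\phi_k|\le t_k^{-1-\nu}$, and \emph{bad} otherwise. The system is \emph{good on} an interval if all sites are good at all times $t_k$ in that interval. If all sites are good at some $t_k\in[T/4,T/2]$ then $\cS_T$ holds.

\section{Averaging the errors}\label{sec:average}

In this section we show that a good system stays good for a polynomially long time. We start with the linearised scheme. For $j\le k$ let $U_{k,j}$ be the convolution operator obtained by applying $P_{h_{i+1}}(\bm I+h_iQ'(\phi_i))$ for $i=j,\dots,k-1$ in turn.

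\begin{lem}\label{lem:linear}
Write $\varrho=(t_j/t_k)^{1+3\nu}$.
\begin{enumerate}[(i),nosep]
\item If $t_k\le2t_j$ then $U_{k,j}$ has norm $O(1)$ on $\ell^\infty$.
\item On constant functions with values in $V$, the norm of $U_{k,j}$ is $O(\varrho)$.
\item If $t_k\ge2t_j$ then the kernel of $U_{k,j}$ has $\ell^2$ norm $O(\varrho\,t_j^{-d/4})$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $|Q'(\phi_i)|=O(1/t_i)$. For the others we use a standard fact. If the eigenvalues of a matrix $\bm L$ have real part less than $b$, then in a suitable norm $\|\bm I+\tau\bm L'\|\le1+b\tau$ for all small $\tau>0$ and all $\bm L'$ close to $\bm L$. By \eqref{ode}, the matrix $t_iQ'(\phi_i)$ is close to $\bm J-\bm I$ once $t_i/t_0$ exceeds a constant, and the earlier factors have bounded product. Applying the fact on $V$ with $b=-1-3\nu$ gives (ii).

For (iii) we apply it on $\R^q$ with $b=d/4-1-3\nu$. Consider a Fourier mode on which $\Delta$ acts as $-\chi$. On this mode $P_h$ acts as the diagonal matrix with entries $\ee^{-h\chi D_i}$. Let $l\ge j$ be the first index with $\chi t_l\ge1$ or $l=k$. Before $l$ the heat factors contribute a bounded amount in any norm, so this part of the product has norm $O((t_l/t_j)^b)$. In the maximum norm, the rest is at most $(t_k/t_l)^C\ee^{-c\chi(t_k-t_l)}$.

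Now $t_k/t_l\le1+\chi t_k$ and $\chi(t_k-t_l)\ge\chi t_k/2-2$. So the whole product has norm $O((t_k/t_j)^b\ee^{-c'\chi t_k})$. By Parseval's identity the kernel has $\ell^2$ norm $O((t_k/t_j)^bt_k^{-d/4})$, as required.
\end{proof}

To exploit the $\ell^2$ bound we need cancellation between errors at distant sites.

\begin{lem}\label{lem:average}
Let $Y(x)$, for $x$ in the torus, be identically distributed real functions of $\omega$. Let $Y'(x)$ be the value of $Y(x)$ after resampling $\omega$ outside $B(x,R)$, where $R\ge1$. Suppose that wop on some event $\cG$ determined by $\omega$ we have $|Y(x)|\le b$ and $Y'(x)=Y(x)$ for all $x$. Let $\bar y=\E\bigl(Y(0)1_{|Y(0)|\le b}\bigr)$. Then for any deterministic $f$, wop on $\cG$,
\[\Bigl|\sum_xf(x)(Y(x)-\bar y)\Bigr|\le bR^{d/2}\|f\|_2\log^2s.\]
\end{lem}

\begin{proof}
Let $\widetilde Y(x)=\E\bigl(Y'(x)1_{|Y'(x)|\le b}\mid\omega\bigr)$. This depends only on $\omega$ in $B(x,R)$, is bounded by $b$, and has mean $\bar y$. Wop on $\cG$ it differs from $Y(x)$ by a negligible multiple of $b$. Partition the torus into $O(R^d)$ classes, each having pairwise distances greater than $2R$. We apply Hoeffding's inequality to $\widetilde Y$ on each class and sum by Cauchy--Schwarz.
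\end{proof}

\begin{lem}\label{lem:stable}(Stability Lemma)
Let $t_k\le s^A$, and suppose that either (i) $s=t_0$, or (ii) $t_k\ge s^{A_1}$. Then wop on the event that the system is good on $[s,t_k)$ we have
$\|u_k-\phi_k\|_\infty\le t_k^{-1-3\nu/2}$.
\end{lem}

\begin{proof}
We work wop on the stated event. In case (i) let $j_0=0$. In case (ii) let $j_0$ be the first index with $t_{j_0}\ge4s$. Then $\cS_T$ holds for all $T\in[t_{j_0},t_k]$; for $T\le4t_0$ this comes from the Poisson configuration at time $0$.

Let $v_j=u_j-\phi_j$. Put $z_{j_0}=v_{j_0}$ and $z_j=v_j-\Pi_j(\bm I+h_{j-1}Q'(\phi_{j-1}))v_{j-1}$ for $j>j_0$. Up to a negligible error,
\[v_k=\sum_{j=j_0}^kU_{k,j}z_j.\]
We have $Q(u_j)=Q(\phi_j)+Q'(\phi_j)v_j+Q(v_j)$. So goodness, the Kinetic Lemma and \eqref{ode} give $\|z_j\|_\infty\le b_j:=Ch_jt_j^{-2-2\nu}$ for $j_0<j\le k$. In case (i), the Chernoff bound for the Poisson configuration gives $\|z_{j_0}\|_\infty\le b_{j_0}:=t_0^{-1-2\nu}$. In case (ii), goodness gives $\|z_{j_0}\|_\infty\le b_{j_0}:=t_{j_0}^{-1-\nu}$. Therefore
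\[\Sigma:=\sum_{j=j_0}^kb_j(t_j/t_k)^{1+3\nu}\]
is $O(t_k^{-1-2\nu})$ in case (i) and $O(s\,t_k^{-1-2\nu})$ in case (ii).

We write a bar for the average over the torus, and first bound $\bar v_k$. The expectation of $\bar\eta_{t_j}$ lies in $V$. Apply Lemma \ref{lem:average} to the coordinates of $\eta_{t_j}$, with $b=s^{A(d+1)}$ and $R=s^{A(d+3)}$, as permitted by \eqref{move} and Lemma \ref{lem:crude}. By the choice of $n$, it shows that $\bar v_j$ is within $s^{-3A}\le b_j$ of $V$. Hence the orthogonal projections of the $\bar v_j$ onto $V$ satisfy the linearised recursion with errors $O(b_j)$. Lemma \ref{lem:linear}(ii) gives $|\bar v_k|=O(\Sigma)$.

It remains to bound $v_k-\bar v_k=\sum_jU_{k,j}(z_j-\bar z_j)$. The terms with $t_k\le2t_j$ contribute $O(\Sigma)$ by Lemma \ref{lem:linear}(i). For the other terms, note that $z_j(x)$ is determined by the system in $B(x,3\sqrt{t_j})$ up to time $t_j$. By Lemma \ref{lem:local}, we can apply Lemma \ref{lem:average} to its coordinates with $b=b_j$ and $R=2Lt_j^{1/2+2C_0\eps}$, where $L=1$ in case (i) and $L=s^{d+4}$ in case (ii).

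Subtracting $\bar z_j$ amounts to subtracting from the kernel of $U_{k,j}$ its average. This does not increase its $\ell^2$ norm and makes its sum zero, so the constant $\bar y$ drops out. By Lemma \ref{lem:linear}(iii),
\[\|U_{k,j}(z_j-\bar z_j)\|_\infty\lesssim L^{d/2}b_j(t_j/t_k)^{1+3\nu}.\]
Thus $\|v_k\|_\infty\lesssim L^{d/2}\Sigma$. In case (ii) we have $sL^{d/2}\le t_k^{\nu/3}$ by the choice of $A_1$. So in both cases $\|v_k\|_\infty\lesssim t_k^{-1-5\nu/3}$, which suffices.
\end{proof}

By induction on $k$, case (i) has the following consequence.

\begin{cor}\label{cor:start}
For $s=t_0$ and any fixed $A$, wop the system is good on $[t_0,t_0^A]$.
\end{cor}

\section{Healing defects}\label{sec:heal}

For the next three lemmas we assume $d>2+2\kappa$ and take $A=A_1A_2$. The Stability Lemma preserves goodness, but does not reduce the probability of a defect. For that we must show that a few defects do no lasting harm.

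\subsection{A one-sided Lipschitz bound}

The key point of the following lemma is that the Lipschitz constant depends on only one of the two densities. The reason is that reactions among excess particles cannot increase their energy.

\begin{lem}\label{lem:lip}
Let $\Phi(u)=u+hQ(u)$. If $u,u'\in[0,\infty)^q$ and $h(|u|+|u'|)$ is sufficiently small then
\[\|\Phi(u)-\Phi(u')\|_E\le(1+h\kappa(u'))\|u-u'\|_E.\]
\end{lem}

\begin{proof}
Let $z$ be the coordinatewise minimum of $u$ and $u'$, and let $f=u-z$. Then
\[\Phi(u)-\Phi(z)=\sum_if_i\Bigl(1-h\sum_jk_{ij}u_j\Bigr)\be_i+h\sum_{i,j}k_{ij}f_iz_j(m_{ij}-\be_j)+\frac h2\sum_{i,j}k_{ij}f_if_jm_{ij}.\]
The coefficients in the first sum are non-negative, so the triangle inequality gives
\[\|\Phi(u)-\Phi(z)\|_E\le\|f\|_E+h\sum_{i,j}k_{ij}f_iz_j\bigl(\|m_{ij}-\be_j\|_E-E_i\bigr)+h\sum_iE_iQ_i(f).\]
The last sum is at most zero by dissipativity. As $z\le u'$, the right side is at most $(1+h\kappa(u'))\|u-z\|_E$. The same argument applies with $u'$ in place of $u$. We add the two bounds, using $\|u-z\|_E+\|u'-z\|_E=\|u-u'\|_E$.
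\end{proof}

\begin{lem}\label{lem:heal}(Healing Lemma)
Fix $m$ and let $S$ be a union of $m$ balls of radius at most $\frac12s^{A_1(d+4)}$. Obtain $\eta'$ from $\eta$ by resampling $\omega$ on $S$. Then wop on the event that $\eta'$ is good on $[s,s^{A_1}]$, the system $\eta$ is good on $[s^{A_2},s^A]$.
\end{lem}

\begin{proof}
We work wop on the stated event and use primes for quantities associated with $\eta'$. By the Stability Lemma and induction, $\eta'$ is good on $[s,s^A]$, with $\|u_k'-\phi_k\|_\infty\le t_k^{-1-3\nu/2}$ for $t_k\ge s^{A_1}$.

Let $s_0=s^{2A_1(d+4)}$, so that $s^{A_2}=s_0^8$. We apply Lemma \ref{lem:local} from time $4s$, with the roles of the systems exchanged. For $t\ge s_0$, they agree up to time $2t$ outside a set $Z_t$, consisting of $m$ balls with the same centres as those of $S$ and radius $2t^{1/2+2C_0\eps}$.

We first show that $\eta$ becomes sparse. Let $W(t)$ count its tokens in $Z_t$ at time $t$. By \eqref{move} we have $W(s_0)\lesssim s_0^{d/2}$. A token counted by $W(2t)$ was at time $t$ either in $Z_t$, or a token of $\eta'$ within distance $\sqrt t\log^3t$ of $Z_{2t}$. So $W(2t)\le W(t)+\tO(t^{d/2-1})$. Along dyadic multiples of $s_0$ this gives $W(t)\lesssim s_0^{d/2}+t^{d/2-1}$, and the second term dominates when $t\ge s_0^3$.

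Hence for all $T\in[s_0^4,s^A]$ the system $\eta$ satisfies $\cS_T$, with a constant multiple of $\eps$ in place of $\eps$. From time $s_0^4$ onwards, the Kinetic Lemma therefore applies to both systems.

Let $w_k=u_k-u_k'$ and $\|w_k\|_1=\sum_x\|w_k(x)\|_E$. Both $w_k$ and $\cE_k-\cE_k'$ are supported on $\tO(t_k^{d/2})$ sites. In particular $\|w_k\|_1\lesssim t_k^{d/2-1}$ for $t_k\ge s_0^4$. At these times $t_ku_k'$ is uniformly close to $\phi_*$, so $\kappa(u_k'(x))\le(d/2-1-\mu)/t_k$ for all $x$. As $\Pi_{k+1}$ is a contraction, Lemma \ref{lem:lip} gives
\[\|w_{k+1}\|_1\le\Bigl(1+(d/2-1-\mu)\frac{h_k}{t_k}\Bigr)\|w_k\|_1+\tO\bigl(h_kt_k^{d/2-2-\delta}\bigr).\]
Since $\mu<\delta/2$, iterating from time $s_0^4$ gives $\|w_k\|_1\lesssim t_k^{d/2-1}(s_0^4/t_k)^\mu$.

Finally, let $t_k\ge s_0^8$ and choose $j$ with $t_k-t_j=\Theta(t_k^{1-3\nu})$. We iterate \eqref{scheme} from $t_j$ to $t_k$ in both systems, bounding the reaction and error terms of step $i$ by $\tO(h_it_k^{-2})$. This gives
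\[\|w_k\|_\infty\lesssim(t_k-t_j)^{-d/2}\|w_j\|_1+(t_k-t_j)t_k^{-2}\lesssim t_k^{-1-\mu/2+3d\nu/2}+t_k^{-1-3\nu}\lesssim t_k^{-1-3\nu}.\]
Together with the bound on $u_k'-\phi_k$, this shows that every site is good for $\eta$ at time $t_k$.
\end{proof}

\subsection{Surgery}

We now show that the defects can almost always be removed by resampling a bounded number of balls. The difficulty is that resampling may create new defects at the boundary, so we try several nested boundaries.

Let $N=5Ad(d+9)$. Say that a scale $s\ge t_0$ is \emph{safe} if, for the system on $\Z^d$, the probability that the origin is bad at some $t_k\in[s,s^{A_1}]$ is at most $s^{-N}$.

\begin{lem}\label{lem:safe}
If $\lambda$ is sufficiently small then every $s\ge t_0$ is safe.
\end{lem}

\begin{proof}
By Corollary \ref{cor:start} and Lemma \ref{lem:crude}, every $s\in[t_0,t_0^{A_2}]$ is safe. It therefore suffices to show that if $s$ is safe then so is $s^{A_2}$. We work on the torus associated with $s$.

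Let $R=s^{A_1(d+3)}$. Let $\cB_x$ be the event that $x$ is bad at some $t_k\in[s,s^{A_1}]$ in the system on $\Z^d$ formed by the particles starting in $B(x,R)$. This event depends only on $\omega$ in $B(x,R)$. By Lemma \ref{lem:crude}, it agrees wop with the corresponding event for the full system, both on the torus and on $\Z^d$. Hence $\sum_x\prob{\cB_x}\le p:=2n^ds^{-N}$. By the choice of $N$ we have $2n^dp\le s^{-N/2}$.

Call $x$ a \emph{defect} if $\cB_x$ occurs, and let $m=4A_2$. By independence, the probability that there are $m$ defects at pairwise distances greater than $2R$ is at most $p^m$. Otherwise all defects lie within distance $2R$ of some $m$-tuple of sites.

For an $m$-tuple $X$ and $j\ge1$, let $S_j(X)$ be the $3jR$-neighbourhood of $X$. Call a set $S$ \emph{stiff} if, conditional on $\omega$ outside $S$, the probability of a defect within distance $R$ of $S$ exceeds $1/2$. By Markov's inequality, a given set is stiff with probability at most $2p$. Whether $S_j(X)$ is stiff depends only on $\omega$ in $S_{j+1}(X)\setminus S_j(X)$, so these events are independent for different $j$. Thus the probability that $S_1(X),\dots,S_m(X)$ are all stiff for some $X$ is at most $n^{dm}(2p)^m$.

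Say that $S$ is a \emph{patch} if it contains all defects and is not stiff. We have shown that, except with probability $2s^{-Nm/2}=2s^{-2NA_2}$, one of the sets $S_j(X)$ with $j\le m$ is a patch.

Fix one of these sets $S$, and let $\eta'$ be obtained by resampling on $S$. Given any $\omega$ for which $S$ is a patch, $\eta'$ has no defects at all with conditional probability at least $1/2$. Indeed, the events $\cB_x$ with $x$ further than $R$ from $S$ are unaffected. So if $\cG$ is the event that $\eta$ is good on $[s^{A_2},s^A]$, then
\[\prob{S\text{ is a patch and }\cG\text{ fails}}\le2\,\prob{\eta'\text{ has no defects and }\cG\text{ fails}}.\]
The right side is negligible by the Healing Lemma. There are only polynomially many choices of $S$, so $\cG$ fails with probability at most $3s^{-2NA_2}$. As $A=A_1A_2$, Lemma \ref{lem:crude} shows that $s^{A_2}$ is safe.
\end{proof}

We conclude by passing from the times $t_k$ to all times.

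\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the system on $\Z^d$, and let $t\in[t_k,t_{k+1}]$ be a time in the relevant range. A given site is bad at $t_k$ or $t_{k+1}$ with probability $O(t^{-N})$. In case (b) this is Lemma \ref{lem:safe}. In case (a) it follows from Corollary \ref{cor:start}, applied with a larger exponent, and Lemma \ref{lem:crude}.

Let $\Lambda$ be a cube of side $t^{1/2-\nu}$. Except with probability $O(t^{d-N})$, all sites within distance $\sqrt t$ of $\Lambda$ are good at both times, and all tokens that visit these sites satisfy \eqref{move} with $T=t$. Assume this. At both times, the number of tokens within distance $\sqrt{h_k}\log^3t$ of the boundary of $\Lambda$ is then at most $|\Lambda|t^{-1-\nu}$. Summing $u_k$ and $u_{k+1}$ over $\Lambda$, we see that the averages of $\eta_{t_k}$ and $\eta_{t_{k+1}}$ over $\Lambda$ are both $\phi_k+O(t^{-1-\nu})$.

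It follows that during $[t_k,t_{k+1}]$ only $O(|\Lambda|t^{-1-\nu})$ tokens enter $\Lambda$, leave it, or are destroyed in it. Every reaction destroys a token, so the average of $\eta_t$ over $\Lambda$ is also $\phi_k+O(t^{-1-\nu})$. This equals $\lambda\phi(\lambda t-1)+O(t^{-1-\nu})$, which proves the statement about cubes.

On the exceptional event we use Cauchy--Schwarz. By the tail bound for the displacement of a token, the number of tokens at a site has second moment $O(t^{2d})$. So this event contributes $O(t^{-2})$ to the expectation of the average. By translation invariance, \eqref{main} follows.
\end{proof}

\end{document}
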